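# Mesoscopic Spectral CLT for Arbitrary Pencils and Polynomials in Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a mesoscopic central limit theorem for the linear eigenvalue statistics of every Hermitian linear pencil, and of every self-adjoint polynomial, in independent random matrices. No flatness, irreducibility or stability is assumed. The theorem holds at every energy on the scales $N^{-\gamma}$ with $\gamma<2/3$, and at all but finitely many energies for $\gamma<1$. Both exponents are optimal. Outside a finite set of energies the variance is an explicit integer multiple of the GUE or GOE variance. The main tool is an optimal averaged local law that holds for all pencils and all matrix-valued spectral parameters.

## 1 Introduction

The eigenvalues of a large Hermitian random matrix $\mathcal H$ are so rigid that a linear statistic $\operatorname{Tr}f(\mathcal H)$ has fluctuations of order one. The statistic is called mesoscopic if $f(x)=g((x-E_0)/\eta)$, where $\eta$ is small but much larger than the eigenvalue spacing near $E_0$. In the bulk of many ensembles it is asymptotically Gaussian with variance
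$$\sigma_0^2[g]=\frac1{2\beta\pi^2}\iint\frac{(g(x)-g(y))^2}{(x-y)^2}\,dx\,dy, \tag{1.1}$$
where $\beta=1$ for real and $\beta=2$ for complex matrices.

This is known on all mesoscopic scales for Wigner matrices [13] and for Wigner-type matrices [17, 19]. For the latter, the edges and cusps are treated in [20]. For dependent entries, Krüger and Nemish [16] proved (1.1) for linear pencils with an $L$-flat self-energy. Erdős and Lee [10] proved it for matrices with decaying correlations, under a fullness condition that implies flatness. Both results concern the bulk.

Flatness fails for many pencils, in particular for the linearizations of noncommutative polynomials. For polynomials, global fluctuations were studied in [5], a local law was proved under stability assumptions in [9], and a mesoscopic CLT in the quadratic case was announced in [16]. Recently Guionnet, Huang and Wang [11] verified stability outside a finite set of bulk energies. They proved a two-resolvent law and, for noncomposite polynomials, bulk universality. Their universality theorem leaves open composite polynomials, the edges and the exceptional energies.

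In this work we remove all structural assumptions from the mesoscopic CLT and treat every energy. Formula (1.1) is false in this generality, and we find the formula that replaces it. We also prove the local law with the optimal error $1/(N\eta)$ at all energies, for all pencils and polynomials.

The proof follows the characteristics of the Dyson equation. This method was developed for Brownian matrix flows [15, 22, 8]. Here the role of time is played by the size of a minor, so no comparison with a Gaussian ensemble is needed. Martingales indexed by rows are classical for global CLTs [4]. We also use the balanced polar decomposition of [1, 2], a Fock space factorization in the spirit of [18], norm bounds of Haagerup–Bożejko type [7], and algebraicity as in [21, 11]. Stability analysis is replaced by a self-consistent, matrix-valued choice of the imaginary part of the spectral parameter.

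## 2 Model and results

**The model.** Fix $d,n\in\mathbb N$ and $K_0=K_0^*,L_1,\dots,L_d\in\mathbb C^{n\times n}$. Let $X_1,\dots,X_d$ be independent $N\times N$ matrices with i.i.d. centered entries of variance $1/N$. Every moment of $\sqrt N$ times an entry is bounded uniformly in $N$. For $\beta=1$ the entries and the coefficient matrices are real. For $\beta=2$ the real and imaginary parts of the entries are independent, each of variance $1/(2N)$. Set
$$\mathbf W=\sum_{\alpha=1}^d\big(L_\alpha\otimes X_\alpha+L_\alpha^*\otimes X_\alpha^*\big),\qquad \mathbf H=K_0\otimes I_N+\mathbf W .$$
We identify $R\in\mathbb C^{n\times n}$ with $R\otimes I_N$ and treat two cases together.

**(I) Pencils.** $\mathcal H=\mathbf H$ and $J=I_n$.

**(II) Polynomials.** $\mathcal H$ is a self-adjoint polynomial in the $X_\alpha,X_\alpha^*$, with real coefficients if $\beta=1$, and $J=e_1e_1^*$. The pencil $\mathbf H$ is a self-adjoint linearization of $\mathcal H$, which always exists [3, 9]. This means that, in the splitting $\mathbb C^n=\mathbb C\oplus\mathbb C^{n-1}$, the block $H_{22}$ has a polynomial inverse and $\mathcal H=H_{11}-H_{12}H_{22}^{-1}H_{21}$. Hence
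$$(\mathbf H-zJ)^{-1}=(0\oplus H_{22}^{-1})+U(\mathcal H-z)^{-1}U^*,\qquad U=\begin{pmatrix}1\\-H_{22}^{-1}H_{21}\end{pmatrix}. \tag{2.1}$$

**Preliminary results about the Dyson equation.** Let $\mathbb H$ be the set of $Z\in\mathbb C^{n\times n}$ with $\operatorname{Im}Z>0$. Put $G(Z)=(\mathbf W-Z)^{-1}$ and $\Gamma[R]=\sum_\alpha(L_\alpha RL_\alpha^*+L_\alpha^*RL_\alpha)$. For $Z\in\mathbb H$ the matrix Dyson equation
$$-M^{-1}=Z+\Gamma[M] \tag{2.2}$$
has a unique solution $M(Z)\in\mathbb H$ [14].

Write $\Gamma[R]=\sum_aB_aRB_a$ with Hermitian $B_a$. Let $\mathsf W=\sum_aB_a\otimes s_a$ with free standard semicircular elements $s_a$, and let $\mathsf E$ be the partial trace onto $\mathbb C^{n\times n}$. Then $M(Z)=\mathsf E\,\mathsf G(Z)$, where $\mathsf G(Z)=(\mathsf W-Z)^{-1}$ [18]. This formula extends $M$ to the connected component $\mathbb D\supset\mathbb H\cup\mathbb H^*$ of the set where $\mathsf W-Z$ is invertible.

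A scalar argument $z\notin\mathbb R$ always stands for $Z(z)=zJ-K_0\in\mathbb D$. Thus $\operatorname{Tr}(\mathcal H-z)^{-1}=\operatorname{Tr}JG(z)$. Define
$$\Phi_{Z,Z'}[R]=M(Z)\Gamma[R]M(Z'),\qquad \mathcal D(z,z')=\det(1-\Phi_{z,z'}).$$
Fix $E_0\in\mathbb R$. By Lemma A.4 there are exponents $a_\pm$ for which
$$\mathcal D_\pm(\zeta,\zeta')=\lim_{\eta\downarrow0}\eta^{-a_\pm}\mathcal D(E_0+\eta\zeta,E_0+\eta\zeta'),\qquad \zeta\in\mathbb C_+,\ \zeta'\in\mathbb C_\pm,$$
is finite and nonzero. The range of scales is governed by
$$\widehat V=\operatorname{Im}M(E_0+i\eta)+\eta,\qquad \theta(\eta)=\Big(1+\big\|\widehat V^{-1/2}\mathsf G(E_0+i\eta)\widehat V^{-1/2}\big\|\Big)^{-1},$$
$$\gamma_*(E_0)=\sup\{\gamma>0:\ \theta(\eta)\ge\eta^{1/\gamma}\text{ for all small }\eta\}.$$

We call $E$ *regular* if $M|_{\mathbb C_+}$ continues analytically to $E$. For such $E$ let
$$\kappa(E)=\dim\ker(1-\Phi_{E+i0,E-i0}).$$
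Since $\operatorname{Im}M(E+i0)$ lies in this kernel, $\kappa\ge1$ in the bulk. Let $\mathcal E$ be the set of $E$ such that $E$ is not regular, or $\mathcal D(E+i0,E+i0)=0$, or $\kappa$ is not constant near $E$.

**Theorem 2.1.** *Let $\mathcal H$ be as in (I) or (II), let $g\in C_c^2(\mathbb R)$ be real valued, and let $f_N(x)=g(N^\gamma(x-E_0))$.*

*(i) For every $E_0\in\mathbb R$ and $0<\gamma<\gamma_*(E_0)$, the statistic $\operatorname{Tr}f_N(\mathcal H)-\mathbb E\operatorname{Tr}f_N(\mathcal H)$ converges in distribution to a centered, possibly degenerate, Gaussian variable with variance*
$$\sigma^2[g]=\frac1{\beta\pi^2}\iint g'(x)g'(y)\log\left|\frac{\mathcal D_+(x+i0,y+i0)}{\mathcal D_-(x+i0,y-i0)}\right|dx\,dy. \tag{2.3}$$

*(ii) We have $\gamma_*(E_0)\ge2/3$ for every $E_0$, and $\gamma_*(E_0)\ge1$ for every regular $E_0$.*

*(iii) The set $\mathcal E$ is finite. For $E_0\notin\mathcal E$ the CLT holds for all $\gamma\in(0,1)$, with $\sigma^2[g]=\kappa(E_0)\,\sigma_0^2[g]$.*

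We write $\Psi\prec\Psi'$ if $\mathbb P(|\Psi|>N^\varepsilon\Psi')\le N^{-D}$ for all $\varepsilon,D>0$ and large $N$. For a matrix $T$ with $n\times n$ blocks $T_{ij}$, set $\langle T\rangle=N^{-1}\sum_iT_{ii}$. We keep the factor $N^{-1}$ also for minors. For $P>0$, set $\|T\|_P=\|P^{1/2}TP^{1/2}\|$.

**Theorem 2.2 (Local law).** *Fix $C>0$. Uniformly in the $L_\alpha$ and in $Z\in\mathbb H$ with $\|L_\alpha\|,\|Z\|,\|(\operatorname{Im}Z)^{-1}\|\le N^C$,*
$$\|\langle G(Z)\rangle-M(Z)\|_{\operatorname{Im}Z}\prec N^{-1}. \tag{2.4}$$
*In particular, in cases (I) and (II), uniformly for $|z|\le N^C$ and $\operatorname{Im}z\ge N^{-C}$,*
$$\operatorname{Tr}(\mathcal H-z)^{-1}-N\operatorname{Tr}JM(z)\prec(\operatorname{Im}z)^{-1}. \tag{2.5}$$

**Remark 2.3 (Comparison with earlier results).** Suppose that $\Gamma$ is $L$-flat. By [16, Proposition A.1 and Section 3.4], no bulk point lies in $\mathcal E$ and $\kappa=1$ in the bulk. So (iii) contains the theorem of [16]. In this case $\operatorname{Im}M$ is comparable to a scalar, and $\theta(\eta)\sim\eta\operatorname{Tr}\operatorname{Im}M(E_0+i\eta)$ on the spectrum. Thus (i) covers all scales above the eigenvalue spacing, including $\gamma<3/4$ at a cubic-root cusp. For noncomposite polynomials of Wigner matrices, [11, Proposition 3.3] gives $\kappa=1$ at all but finitely many bulk energies, so (1.1) holds there.

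**Remark 2.4 (Examples and sharpness).** Let $S_\alpha=(X_\alpha+X_\alpha^*)/\sqrt2$. In the bulk, $S_1\oplus S_2$ has $\kappa=2$ and $S_1\oplus S_1$ has $\kappa=4$. For $\left(\begin{smallmatrix}0&X_1\\X_1^*&0\end{smallmatrix}\right)$ the energy $0$ is regular, and the kernel in (2.3) is $\log|(x+y)/(x-y)|$.

Now take Gaussian entries and $0\not\equiv g\ge0$. For $S_1$, the uncentered statistic has a nonnegative, nonconstant limit both at $\gamma=1$ in the bulk and at $\gamma=2/3$ at the edge. These are linear statistics of the sine and Airy processes, and they are not Gaussian. Hence neither exponent in (ii) can be increased. By Cramér's decomposition theorem, the CLT also fails for $S_1\oplus(S_2+2)$ at $E_0=0$ and $\gamma=2/3$, although the density there is positive and finite. An exceptional set is therefore necessary even in the bulk. We do not claim that $\gamma_*(E_0)$ is optimal at every individual energy of every model.

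**Structure of the proof.** Section 3 proves Theorem 2.2. In Section 4.1 we expand the log-determinant as a martingale at a class of admissible spectral parameters. Section 4.2 transfers the expansion to the parameters $Z(z)$, and Section 4.3 proves Theorem 2.1(i). Appendix A contains the deterministic results, including parts (ii) and (iii).

## 3 Local law

### 3.1 Notation and preliminary reductions

A quantity is *polynomially bounded* if it is at most $N^C$ for a fixed $C$. Whenever we pass from a bound $\prec$ to moments, conditional expectations or integrals, the variables involved have polynomially bounded moments. "With high probability" means with probability at least $1-N^{-D}$ for every $D$.

We only use the following form of the blocks of $\mathbf W$:
$$W_{ij}=W_{ji}^*=N^{-1/2}\sum_aC_a\omega^a_{ij}\quad(i<j),\qquad W_{ii}=N^{-1/2}\sum_aD_a\omega^a_{ii},$$
$$\Gamma[R]=\sum_aC_aRC_a^*=\sum_aC_a^*RC_a. \tag{3.1}$$
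Here $a$ runs over a fixed finite set. The $\omega^a_{ij}$ are independent, real, centered, of variance one, and have bounded moments. The $D_a$ are Hermitian linear combinations of the $C_b,C_b^*$ with bounded coefficients.

For $\beta=1$ the $C_a$ are the real matrices $L_\alpha,L_\alpha^*$. For $\beta=2$ they are $2^{-1/2}(L_\alpha,iL_\alpha,L_\alpha^*,-iL_\alpha^*)$, and $\sum_aC_a\otimes C_a=0$. These two properties are not used before Section 4. Pencils in Wigner matrices, with independent real and imaginary parts if $\beta=2$, have the same form, so both theorems apply to them as well.

Let $G^{[k]}$ be the resolvent of the minor with block indices $i,j\le k$. Let $\mathbb E_k$ be the conditional expectation given the variables $\omega^a_{ij}$ with $i,j\le k$.

Fix $Z\in\mathbb H$. Put $M=M(Z)$, $Y=\operatorname{Im}Z$ and $V=\operatorname{Im}M$, and let $\lambda=\lambda(Z)$ be the smallest eigenvalue of $V^{1/2}YV^{1/2}$. We call $Z$ *admissible* if $\lambda\ge N^{-1+\tau}$ for a fixed $\tau>0$, and then write $\psi=(N\lambda)^{-1/2}$. For $t\in[0,1]$ define
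$$Z_t=Z+(1-t)\Gamma[M],\qquad Y_t=\operatorname{Im}Z_t,\qquad \ell_t=1+\operatorname{Tr}Y_t^{-1}\Gamma[V]=1-\partial_t\log\det Y_t .$$
The matrix $M$ also solves (2.2) with $(Z,\Gamma)$ replaced by $(Z_t,t\Gamma)$.

The congruence $(\mathbf W,Z)\mapsto(Q\mathbf WQ^*,QZQ^*)$ sends $G$ to $(Q^*)^{-1}GQ^{-1}$, and acts on $M$ in the same way. It preserves the form (3.1), the numbers $\lambda$ and $\ell_t$, and the left side of (2.4). By diagonalizing $\operatorname{Re}M$ and $\operatorname{Im}M$ simultaneously and rescaling, we can make $M$ diagonal and unitary. We call these *balanced coordinates* and use them in the rest of this subsection.

The imaginary part of (2.2) now reads $V=Y+\Gamma[V]$. Thus $Y_t$ decreases, $\ell_t$ increases, and for admissible $Z$
$$\lambda V^{-1}\le Y\le Y_t\le V\le I,\qquad \ell_t\lesssim\lambda^{-1},\qquad \frac1N\sum_{k=0}^N\ell_{k/N}\lesssim\log N. \tag{3.2}$$
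The last bound follows from $\int_0^1\ell_t\,dt=1+\log\det V-\log\det Y$.

The norm $|X|=\max_\pm\|V^{\pm1/2}XV^{\mp1/2}\|$ is submultiplicative, and $|M^{\pm1}|=1$. Summing squared Hilbert–Schmidt norms over $a$ and using (3.1), we obtain
$$|C_a|\lesssim1,\qquad \|Y_t^{-1/2}C_aV^{1/2}\|\le\ell_t^{1/2}, \tag{3.3}$$
and the same bounds for $C_a^*$. Also $\|Y_t^{-1/2}V^{-1/2}\|\le\lambda^{-1/2}$. Inserting powers of $V$ and $Y_t$ gives, for $X\in\mathbb C^{n\times n}$,
$$\begin{gathered}|X|\le\|X\|_{V^{-1}}\le\lambda^{-1}\|X\|_{Y_t},\qquad \|X\|_{Y_t^{-1}}\le\lambda^{-1}\|X\|_V,\qquad \|\Gamma[X]\|_{V^{\pm1}}\lesssim\|X\|_{V^{\pm1}},\\ \|\Gamma[X]\|_V\lesssim\ell_t\|X\|_{Y_t},\qquad |\Gamma[X]|\lesssim(\ell_t/\lambda)^{1/2}\|X\|_{Y_t},\\ \|C_bXC_a^*\|_{Y_t^{-1}}\lesssim(\ell_t/\lambda)^{1/2}\|V^{-1/2}XV^{1/2}\|.\end{gathered}\tag{3.4}$$

For block matrices let $\|T\|_{\rm hs}^2=N^{-1}\operatorname{Tr}T^*T$ and
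$$[T]_t=\|Y_t^{1/2}TV^{-1/2}\|_{\rm hs}+\|V^{-1/2}TY_t^{1/2}\|_{\rm hs}.$$
The Cauchy–Schwarz inequality and (3.3) yield
$$\begin{gathered}\|\langle TXT'\rangle\|_{Y_t}\le[T]_t[T']_t\|X\|_V,\qquad \|\langle TXT'\rangle\|_{V^{-1}}\le[T]_t[T']_t\|X\|_{Y_t^{-1}},\\ \big|\Gamma[\langle T\,\Gamma[X]\,T'\rangle]\big|\lesssim\ell_t[T]_t[T']_t|X|.\end{gathered}\tag{3.5}$$
For the last bound, weight both $T$ and $T'$ by $Y_t^{1/2}$ on one side and $V^{-1/2}$ on the other, and use the second bound in (3.3) twice.

We call a resolvent $G$ of a minor *$t$-controlled* if $[G]_t+\|G\|_{Y_t}\lesssim1$. Recall the Ward identity $\operatorname{Im}G(Z')=G(\operatorname{Im}Z')G^*=G^*(\operatorname{Im}Z')G$. It shows that $G(Z')$ is $t$-controlled if $\|Z'-Z_t\|_{Y_t^{-1}}=o(1)$ and $\operatorname{Im}\langle G\rangle\le2V$. By the resolvent identity, the property survives a further change of $Z'$ that is $o(1)$ in the same norm. If $G$ and $G'$ are $t$-controlled, then $[GRG']_t\lesssim\|R\|_{Y_t^{-1}}$.

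Finally, let $\mathbf w=(W_{ik})_{i<k}$, and let $T$ be independent of $\mathbf w$. Then $q(T)=\mathbf w^*T\mathbf w-\Gamma[\langle T\rangle]$ is a centered quadratic form in the $\omega^a_{ik}$. The $L^p$ norm of such a form is at most $C_p$ times the Euclidean norm of its coefficients. By (3.3),
$$\mathbb E\big[\,|q(T)|^p\,\big|\,T\big]^{1/p}\lesssim_p(\ell_t/N)^{1/2}[T]_t,\qquad \big(\mathbb E|W_{kk}|^p\big)^{1/p}\lesssim_pN^{-1/2}. \tag{3.6}$$

### 3.2 Admissible spectral parameters

**Proposition 3.1.** *The bound (2.4) holds uniformly for admissible $Z$.*

*Proof.* We work in balanced coordinates and write the index $k$ for $t=k/N$. Define a random characteristic by $\widehat Z_0=-M^{-1}$ and
$$u_k=\langle G^{[k]}(\widehat Z_k)\rangle,\qquad m_k=-(\widehat Z_k+\Gamma[u_k])^{-1},\qquad \widehat Z_{k+1}=\widehat Z_k-N^{-1}\Gamma[m_k].$$
With $\mathcal N_k=u_k-N^{-1}\sum_{j<k}m_j$ we have the exact identity
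$$m_k^{-1}=M^{-1}-\Gamma[\mathcal N_k].$$
Let $\Lambda=N^\delta$ with $0<\delta<\tau/2$. Let $k_*$ be the first $k$ with $\|\mathcal N_k\|_{Y_k}>\Lambda/N$.

*Step 1: bounds before the stopping time.* For $k<k_*$, (3.4) gives $\|\Gamma[\mathcal N_k]\|_{V^{-1}}\lesssim\Lambda\psi^2=o(1)$ and $\|\Gamma[\mathcal N_k]\|_V\lesssim\ell_k\Lambda/N$. Hence $|m_k|\le2$, and $m_k-M=m_k\Gamma[\mathcal N_k]M$ obeys the same two bounds. Summing and using (3.2), we get for $k<k_*$
$$\|\widehat Z_k-Z_k\|_V+\Big\|\frac1N\sum_{j<k}(m_j-M)\Big\|_V\lesssim\frac{\Lambda\log N}N,\qquad \Big\|u_k-\frac kNM\Big\|_{V^{-1}}=o(1). \tag{3.7}$$
In particular $\|\widehat Z_k-Z_k\|_{Y_k^{-1}}=o(1)$, so $G=G^{[k]}(\widehat Z_k)$ is $k$-controlled. So is $G'=G^{[k]}(\widehat Z_{k+1})$, because $N^{-1}\|\Gamma[m_k]\|_{Y_k^{-1}}\lesssim\psi^2$.

*Step 2: adding one row.* Let $k<\min(k_*,N)$, $m=m_k$ and $\|R\|_{Y_k^{-1}}\le1$. The resolvent identity gives $G'-G=-N^{-1}G\Gamma[m]G'$. Let $\mathbf w$ be the new column. By (3.5), its Schur complement satisfies
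$$S=W_{k+1,k+1}-\widehat Z_{k+1}-\mathbf w^*G'\mathbf w=m^{-1}+\xi+O(\ell_k/N),\qquad \xi=W_{k+1,k+1}-q(G'),$$
in the norm $|\cdot|$. By (3.6), $S^{-1}=m-m\xi m+O_\prec(\ell_k/N)$.

Put $T=R+\Gamma[\langle G'RG'\rangle]$. Then $|T|\lesssim1$ by (3.4) and (3.5). Block inversion gives
$$N\operatorname{Tr}R(u_{k+1}-\langle G'\rangle)=\operatorname{Tr}S^{-1}\big(T+q(G'RG')\big)=\operatorname{Tr}mT+d_k+O_\prec(\ell_k/N).$$
Here $d_k=\operatorname{Tr}(m\,q(G'RG')-m\xi mT)$ satisfies $\mathbb E_kd_k=0$, and its conditional $L^p$ norms are $O((\ell_k/N)^{1/2})$.

Next, $\operatorname{Tr}mT=\operatorname{Tr}Rm+\operatorname{Tr}R\langle G'\Gamma[m]G'\rangle$, while $N\operatorname{Tr}R(\langle G'\rangle-u_k)=-\operatorname{Tr}R\langle G\Gamma[m]G'\rangle$. The two terms with resolvents add up to
$$-N^{-1}\operatorname{Tr}\Gamma[m]\big\langle G'\,\Gamma[m]\,G'RG\big\rangle=O(\ell_k/N),$$
by the last bound in (3.5). Therefore
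$$N\operatorname{Tr}R(\mathcal N_{k+1}-\mathcal N_k)=d_k+O_\prec(\ell_k/N).$$

*Step 3: removing the stopping time.* Fix $l\le N$ and take $R=Y_l^{1/2}E_{pq}Y_l^{1/2}$, where $E_{pq}$ is a matrix unit. Since $Y_l\le Y_k$, Step 2 applies for all $k<l\wedge k_*$. Burkholder's inequality and (3.2) give $\|\mathcal N_{l\wedge k_*}\|_{Y_l}\prec1/N$. A union bound over $l$ shows that $k_*>N$ with high probability.

On this event, (3.7) and $Y\le V$ give $\|u_N-M\|_Y\lesssim\Lambda\log N/N$. Both $G(\widehat Z_N)$ and $G(Z)$ are controlled at $t=1$, so (3.5) gives
$$\|\langle G(Z)\rangle-u_N\|_Y=\|\langle G(Z)(Z-\widehat Z_N)G(\widehat Z_N)\rangle\|_Y\lesssim\Lambda\log N/N .$$
Since $\delta$ is arbitrary, the proof is complete. ∎

### 3.3 Proof of Theorem 2.2

Write $Z=X+iY$ and let $\epsilon=N^{-1+\tau}\le1/2$. For $Y'\ge0$ set $\widetilde Z=Z+iY'$ and $\widetilde Y=Y+Y'$. The Ward identity gives
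$$(\operatorname{Im}\mathsf G(\widetilde Z))^{-1}=(\mathsf W-X)\widetilde Y^{-1}(\mathsf W-X)+\widetilde Y.$$
By the operator Jensen inequality,
$$(\operatorname{Im}M(\widetilde Z))^{-1}\le Y'+A,\qquad A=Y+XY^{-1}X+\Gamma[Y^{-1}].$$
Thus $Y'\mapsto\epsilon(\operatorname{Im}M(Z+iY'))^{-1}$ maps the compact convex set $\{0\le Y'\le A\}$ continuously into itself. Let $Y'$ be a fixed point, which exists by Brouwer's theorem. Then $\lambda(\widetilde Z)\ge\epsilon$, and Proposition 3.1 applies at $\widetilde Z$.

Let $h(s)=\operatorname{Tr}Y'\operatorname{Im}\langle G(Z+isY')\rangle$. Proposition 3.1 and the fixed point equation give $h(1)\le n\epsilon+O_\prec(1/N)$. The function $\zeta\mapsto\operatorname{Tr}Y'\langle G(Z+\zeta Y')\rangle$ is Herglotz, so $sh(s)$ is increasing. Also $h(s)\le\operatorname{Tr}Y'Y^{-1}$, which is polynomially bounded. It follows that $\int_0^1h(s)\,ds\prec\epsilon$.

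By the Cauchy–Schwarz inequality and the Ward identity,
$$\|\partial_s\langle G(Z+isY')\rangle\|_Y\le\|Y^{1/2}GY'^{1/2}\|_{\rm hs}\|Y'^{1/2}GY^{1/2}\|_{\rm hs}\le h(s).$$
Hence $\|\langle G(Z)\rangle-\langle G(\widetilde Z)\rangle\|_Y\prec\epsilon$. The same argument for $\mathsf G$ gives $\|M(Z)-M(\widetilde Z)\|_Y\prec\epsilon$. Since $Y\le\widetilde Y$ and $\tau$ is arbitrary, (2.4) follows.

For (2.5), apply (2.4) at $Z(z)+iN^{-C'}$, whose imaginary part dominates $(\operatorname{Im}z)J$. The shift is negligible for large $C'$, because $\mathsf G(z)$ and, with high probability, $G(z)$ are polynomially bounded. In case (II) this follows from (2.1). ∎

For $Z\in\mathbb H^*$ we define $Z_t=((Z^*)_t)^*$, and we take $Y_t,V,\ell_t,\lambda$ to be those of $Z^*$. Primes refer to a second parameter $Z'$.

**Corollary 3.2.** *Let $Z,Z'\in\mathbb H\cup\mathbb H^*$ obey the bounds of Theorem 2.2, and let $t=k/N$. Let $G,G'$ be the resolvents at $Z_t,Z'_t$ of a minor of size $k$, $k-1$ or $k-2$. With $\mathcal M_t[R]=t(1-t\Phi_{Z,Z'})^{-1}[MRM']$,*
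$$\|\langle G\rangle-tM\|_{Y_t}\prec\frac1N,\qquad \big\|Y_t^{1/2}(\langle GRG'\rangle-\mathcal M_t[R])Y_t'^{1/2}\big\|\prec\frac{\|Y_t^{-1/2}RY_t'^{-1/2}\|}N. \tag{3.8}$$

*Proof.* A minor of size $k$ is an ensemble of the form (3.1) in dimension $k$, with self-energy $t\Gamma$. So Theorem 2.2 gives the first bound for $k\ge N^\delta$. For $k<N^\delta$ both terms are $O(k/N)$. Removing a row changes $Y_t^{1/2}GY_t^{1/2}$ by a matrix of bounded rank and norm, which costs $O(1/N)$.

For the second bound, normalize $\|Y_t^{-1/2}RY_t'^{-1/2}\|=1$. Choose signs $\varepsilon,\varepsilon'$ with $\varepsilon Z,\varepsilon'Z'\in\mathbb H$. Apply the same argument to $\varepsilon\mathbf W\oplus\varepsilon'\mathbf W$ at the parameter $\left(\begin{smallmatrix}\varepsilon Z_t&R\\0&\varepsilon'Z_t'\end{smallmatrix}\right)$, whose imaginary part is comparable to $Y_t\oplus Y_t'$. The upper right block of the resolvent is $\varepsilon\varepsilon'GRG'$. Lemma A.1 identifies its deterministic counterpart. ∎

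## 4 Central limit theorem

From now on all coefficients and spectral parameters are polynomially bounded, as are the inverse imaginary parts of admissible parameters. If $\beta=1$, all spectral parameters are symmetric matrices. Then $G$ and $M$ are symmetric and $Y_t$ is real.

For $Z\in\mathbb H$ define, with the principal branch of the logarithm,
$$\mathcal L(Z)=\operatorname{Tr}\log(\mathbf W-Z),\qquad F(Z)=\operatorname{Tr}\log M^{-1}+\tfrac12\operatorname{Tr}M\Gamma[M].$$
Their derivatives in the direction $R$ are $-\operatorname{Tr}RG$ and $-\operatorname{Tr}RM$. Both functions extend by continuity to the parameters $Z(z)$, $z\in\mathbb C_+$.

### 4.1 Martingale expansion of $\mathcal L$

Let $\operatorname{Tr}_{\rm op}$ denote the trace of a linear map on $\mathbb C^{n\times n}$. Let $\varkappa^a_{ik}$ be the fourth cumulant of $\omega^a_{ik}$, and put $\varkappa_a=N^{-2}\sum_{i<k}\varkappa^a_{ik}$. On $\mathbb D\times\mathbb D$ define the holomorphic kernel
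$$\begin{aligned}\mathcal K(Z,Z')={}&-\tfrac2\beta\operatorname{Tr}_{\rm op}\log(1-\Phi_{Z,Z'})-\tfrac2\beta\sum_a\operatorname{Tr}(MC_a)\operatorname{Tr}(M'C_a^*)\\&+\sum_a\operatorname{Tr}(MD_a)\operatorname{Tr}(M'D_a)+\sum_a\varkappa_a\operatorname{Tr}(MC_a^*MC_a)\operatorname{Tr}(M'C_a^*M'C_a).\end{aligned}\tag{4.1}$$
The traces over $\mathbb C^n$ in (4.1) are invariant under congruence. By (3.3) they are $O(1)$ at all points of $\mathbb D$ in the closure of $\mathbb H\cup\mathbb H^*$. By Lemma A.1, $\mathcal K\prec1$ at such points whenever $\mathsf G(Z)$ and $\mathsf G(Z')$ are polynomially bounded.

**Proposition 4.1.** *For admissible $Z$ there are martingale differences $\mathfrak m_k(Z)\prec(\ell_{k/N}/N)^{1/2}$ and a deterministic $b(Z)\prec1$ such that*
$$\mathcal L(Z)-NF(Z)=\sum_{k=1}^N\mathfrak m_k(Z)+b(Z)+O_\prec(\psi). \tag{4.2}$$
*In particular the left side is $O_\prec(1)$. Set $\mathfrak m_k(Z^*)=\overline{\mathfrak m_k(Z)}$. If $Z'$ or $Z'^*$ is also admissible, then*
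$$\sum_k\mathbb E_{k-1}\big[\mathfrak m_k(Z)\mathfrak m_k(Z')\big]=\mathcal K(Z,Z')+O_\prec(\psi+\psi'). \tag{4.3}$$
*The function $b$ extends holomorphically to $\mathbb D$. It is polynomially bounded wherever $Z$ and $\mathsf G(Z)$ are.*

*Proof.* Norms are taken in the balanced coordinates of the parameter concerned.

*Step 1: increments.* Let $t=k/N$ and $G=G^{[k-1]}(Z_t)$. Put $\Delta=\langle G\rangle-tM$ and $\xi=W_{kk}-q(G)$. By (3.8) and (3.4), $G$ is $t$-controlled with high probability. Together with (3.6) this gives
$$|\xi|\prec(\ell_t/N)^{1/2}\lesssim\psi,\qquad |\Gamma[\Delta]|\prec\psi(\ell_t/N)^{1/2}.$$
The Schur complement of the $k$-th row is $S=M^{-1}+\xi-\Gamma[\Delta]$. In particular $|S^{-1}-M|\prec\psi$. The same computation for any other row shows that
$$|G_{ii}-M|\prec\psi. \tag{4.4}$$

Let $\mathcal L_k$ be the log-determinant of the $k$-th minor at $Z_{k/N}$, with $\mathcal L_0=0$. Then
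$$\mathcal L_k-\mathcal L_{k-1}=\operatorname{Tr}\log S-\operatorname{Tr}\log\big(1-N^{-1}\Gamma[M]G\big).$$
The branches agree by continuity, since matrices with negative imaginary part form a convex set.

We expand both logarithms to second order. The term of order $j\ge3$ in the second one is $O((C\psi^2)^{j-2}\ell_t/N)$, by (3.5) and $N^{-1}\|\Gamma[M]\|_{Y_t^{-1}}\lesssim\psi^2$. The two terms linear in $\Delta$ cancel, and we obtain
$$\begin{aligned}\mathcal L_k-\mathcal L_{k-1}={}&\operatorname{Tr}\log M^{-1}+t\operatorname{Tr}M\Gamma[M]+\operatorname{Tr}M\xi\\&-\tfrac12\operatorname{Tr}(M\xi M\xi)+\tfrac1{2N}\operatorname{Tr}\Gamma[M]\langle G\Gamma[M]G\rangle+O_\prec(\psi\ell_t/N).\end{aligned}\tag{4.5}$$
We set $\mathfrak m_k=\operatorname{Tr}M\xi$.

*Step 2: conditional covariances.* For deterministic $A,A'$ put $P_{ab}=C_bAC_a^*$ and $P'_{ab}=C_bA'C_a^*$. The covariance formula for quadratic forms gives
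$$\begin{aligned}N\,\mathbb E_{k-1}[\operatorname{Tr}A\xi\,\operatorname{Tr}A'\xi']={}&\sum_a\operatorname{Tr}AD_a\operatorname{Tr}A'D_a+\frac1N\sum_{a,i}\varkappa^a_{ik}\operatorname{Tr}P_{aa}G_{ii}\operatorname{Tr}P'_{aa}G'_{ii}\\&+\frac1N\sum_{a,b,i,j}\operatorname{Tr}P_{ab}G_{ij}\,\big(\operatorname{Tr}P'_{ba}G'_{ji}+\operatorname{Tr}P'_{ab}G'_{ij}\big).\end{aligned}\tag{4.6}$$
For $\beta=2$ the last term vanishes, because $\sum_aC_a\otimes C_a=0$. For $\beta=1$ it equals the preceding term with $A'$ transposed, because $G'$ is symmetric.

Splitting $P$ and $P'$ into matrices of rank one, we deduce from (3.8) that
$$\frac1N\sum_{i,j}\operatorname{Tr}PG_{ij}\operatorname{Tr}P'G'_{ji}=\operatorname{Tr}_{\rm op}\big(R\mapsto P\mathcal M_t[R]P'\big)+O_\prec\big(N^{-1}\|P\|_{Y_t^{-1}}\|P'\|_{Y_t'^{-1}}\big).$$
The error bound is invariant under congruence. For $\beta=1$ it is also invariant under transposing $P'$ in the original coordinates. By (3.4) and (4.4), we may therefore replace the resolvents in (4.6) by their deterministic approximations, with error
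$$O_\prec\Big((\psi+\psi')(\ell_t\ell_t')^{1/2}\,\|V^{-1/2}AV^{1/2}\|\,\|V'^{-1/2}A'V'^{1/2}\|\Big). \tag{4.7}$$

For $A=M$ and $A'=M'$, the second line of (4.6) becomes $\frac2\beta\operatorname{Tr}_{\rm op}\,t\Phi^2(1-t\Phi)^{-1}$, where $\Phi=\Phi_{Z,Z'}$. Its integral over $[0,1]$ is $-\frac2\beta\operatorname{Tr}_{\rm op}(\log(1-\Phi)+\Phi)$. By (3.2), $\Phi_{Z,Z^*}[V]\le(1-\lambda)V$. The same argument applies to $\Phi_{Z^*,Z}$ and to $Z'$. So by (A.2) the spectral radius of $\Phi$ is at most $1-\min(\lambda,\lambda')$, and the Riemann sum differs from the integral by $O(\psi^2+\psi'^2)$. Summing the errors with (3.2) proves (4.3).

*Step 3: the deterministic correction.* Since $\operatorname{Tr}(M\xi M\xi)\prec\ell_t/N$, Burkholder's inequality lets us replace these terms by their conditional expectations, with total error $O_\prec(\psi)$. In balanced coordinates write
$$\operatorname{Tr}(M\xi M\xi)=\sum_{p,q}\operatorname{Tr}(E_{qp}M\xi)\operatorname{Tr}(E_{pq}M\xi)$$
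and apply Step 2. The product of the two norms in (4.7) equals one, since $V$ and $M$ are diagonal. In the last explicit term of (4.5), (3.8) and (3.4) allow us to replace $\langle G\Gamma[M]G\rangle$ by $\mathcal M_t[\Gamma[M]]$, with error $O_\prec(\psi^2\ell_t/N)$.

Summing (4.5) now gives (4.2), and $b\prec1$ by (3.2). The resulting $b$ does not depend on the coordinates. It is an average over $k$ of polynomials of bounded degree in the entries of $M(Z)$ and $(1-t\Phi_{Z,Z})^{-1}$, with polynomially bounded coefficients. The last assertion therefore follows from Lemma A.1. ∎

### 4.2 Removing admissibility

The parameter $Z(z)$ need not be admissible, because $\operatorname{Im}M(z)$ may have very small eigenvalues. We enlarge the imaginary part and show that this does not affect the fluctuations. Let $r$ be a fixed positive power of $N$.

**Lemma 4.2.** *Suppose that $\phi$ is holomorphic and polynomially bounded on $|\zeta|\le r^2$ with high probability. Suppose also that $\phi(ijr)\prec1$ for every fixed $j\in\mathbb N$. Then $\phi(\zeta)-\phi(0)\prec1/r$ for bounded $\zeta$.*

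*Proof.* For a large fixed $p$, the Taylor polynomial of degree $p$ approximates $\phi$ within $1/r$ on $|\zeta|\le(p+1)r$. Lagrange interpolation at $ir,\dots,i(p+1)r$ shows that its coefficients, as a polynomial in $\zeta/r$, are $O_\prec(1)$. ∎

**Lemma 4.3.** *Let $Z\in\mathbb D$ with $\operatorname{Im}Z\ge0$. Let $P>0$, with $P$ and $P^{-1}$ polynomially bounded and $P$ real if $\beta=1$. Suppose that $\mathsf T=P^{1/2}\mathsf G(Z)P^{1/2}$ satisfies, for a fixed $c>0$,*
$$\|\mathsf T\|\le\tfrac12r^{-2},\qquad \mathsf E\,\mathsf T\mathsf T^*\ge N^{-1+c},\qquad \mathsf E\,\mathsf T^*\mathsf T\ge N^{-1+c}.$$

*(a) The parameter $Z+isP$ is admissible for $1\le s\le r^2$. For bounded $s$, both $b(Z+isP)$ and $\mathcal K(Z+isP,Z')$ are within $O_\prec(1/r)$ of their values at $s=0$. Here $Z'\in\mathbb D$ is any point in the closure of $\mathbb H\cup\mathbb H^*$ with $\mathsf G(Z')$ polynomially bounded.*

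*(b) With high probability, $\|G(Z)\|_P\le1$.*

*Proof.* (a) For $|\zeta|\le r^2$ we have $P^{1/2}\mathsf G(Z+\zeta P)P^{1/2}=\mathsf T(1-\zeta\mathsf T)^{-1}$. The Ward identity gives
$$P^{1/2}\operatorname{Im}M(Z+isP)P^{1/2}\ge\tfrac14\mathsf E\,\mathsf T\mathsf T^*,$$
which proves admissibility. The remaining claims follow from Lemma 4.2, applied to $b(Z+\zeta P)$ and $\mathcal K(Z+\zeta P,Z')$.

(b) Write $Z=X+iY$. A constant $2\times2$ unitary conjugates
$$\begin{pmatrix}\mathbf W-X&Y\\Y&X-\mathbf W\end{pmatrix}\quad\text{to}\quad\begin{pmatrix}0&\mathbf W-Z\\(\mathbf W-Z)^*&0\end{pmatrix}.$$
The first matrix is a pencil of the same symmetry class, evaluated at a Hermitian parameter. It satisfies the hypotheses with the weight $P\oplus P$. So we may assume that $Z$ is Hermitian.

By (a) and (4.3), the martingale $\sum_k(\mathfrak m_k(Z+isP)-\mathfrak m_k(Z+iP))$ has predictable quadratic variation $O_\prec(N^{-c'})$ for bounded $s\ge1$. Here and below $c'>0$ may change from line to line. Its increments are also $O_\prec(N^{-c'})$. The Burkholder–Rosenthal inequality, (4.2) and (a) give
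$$(\mathcal L-NF)(Z+isP)-(\mathcal L-NF)(Z+iP)\prec N^{-c'}. \tag{4.8}$$

Let $\mathbf A=P^{-1/2}(\mathbf W-Z)P^{-1/2}$. Up to a constant independent of $s$, the real part of $(\mathcal L-NF)(Z+isP)$ is
$$\tfrac12\operatorname{Tr}\log(\mathbf A^2+s^2)-\tfrac N2\operatorname{Tr}\mathsf E\log(\mathsf T^{-2}+s^2).$$
Consider the positive function
$$\varphi(x)=\sum_{j=0}^p(-1)^{j+1}\binom pj\log(x^2+1+j)=(p-1)!\int_{[0,1]^p}\Big(x^2+1+\sum_iv_i\Big)^{-p}dv.$$
The coefficients in the sum add up to zero, so (4.8) gives
$$\operatorname{Tr}\varphi(\mathbf A)=N\operatorname{Tr}\mathsf E\,\varphi(\mathsf T^{-1})+O_\prec(N^{-c'})=O(Nr^{-4p})+O_\prec(N^{-c'}).$$
For large $p$ this is $o(1)$. Since $\varphi\gtrsim1$ on $[-1,1]$, the matrix $\mathbf A$ has no eigenvalue there, with high probability. ∎

**Proposition 4.4.** *Let $\eta=N^{-\gamma}$, suppose that $\theta=\theta(\eta)\ge N^{-1+\tau}$, and put $r=N^{\tau/20}$. There are $P>0$ and $c=c(\tau)>0$ with the following property. Uniformly for $|z-E_0|\lesssim\eta$ and $\operatorname{Im}z\ge\eta/r$, the parameter $\widetilde Z=Z(z)+iP$ is admissible and*
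$$\mathcal L(z)-NF(z)=\sum_k\mathfrak m_k(\widetilde Z)+b(\widetilde Z)+O_\prec(N^{-c}).$$
*For two such points $z,z'$, the kernels $\mathcal K(\widetilde Z,\widetilde Z')$ and $\mathcal K(\widetilde Z,\widetilde Z'^*)$ equal $\mathcal K(z,z')$ and $\mathcal K(z,\bar z')$ up to $O(N^{-c})$.*

*Proof.* Let $z_0=E_0+i\eta$, $\mathsf G_0=\mathsf G(z_0)$ and $\widehat Y=\eta+\theta\widehat V^{-1}$. By Lemma A.2, the three quantities
$$\eta\|\mathsf G_0\|,\qquad \theta\|\mathsf G_0\|_{\widehat V^{-1}},\qquad \eta\theta\big(\|\mathsf G_0\widehat V^{-1/2}\|^2+\|\widehat V^{-1/2}\mathsf G_0\|^2\big)$$
are $O(1)$. Hence $\|\mathsf G_0\|_{\widehat Y}\lesssim1$. Since $\widehat Y\ge\eta$, the identity
$$\mathsf G(z)=\mathsf G_0+(z-z_0)\mathsf G_0J\mathsf G_0+(z-z_0)^2\mathsf G_0J\mathsf G(z)J\mathsf G_0$$
then gives $\|\mathsf G(z)\|_{\widehat Y}\lesssim r$.

Moreover $\mathsf G_0=\mathsf G(z)(1+(z_0-z)J\mathsf G_0)$, and the last factor is bounded. By Lemma A.2,
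$$\mathsf E[\mathsf G(z)\widehat Y\mathsf G(z)^*]\gtrsim\eta\,\mathsf E[\mathsf G_0\mathsf G_0^*]\gtrsim\widehat V,$$
and likewise with the adjoint on the left. Also $\widehat Y^{1/2}\widehat V\widehat Y^{1/2}\ge\theta$. Thus Lemma 4.3 applies at $Z(z)$ with either weight $r^{-4}\widehat Y$ or $r^{-7}\widehat Y$.

Take $P=r^{-7}\widehat Y$. Part (b) with the first weight gives $\|G(z)\|_P\le r^{-3}$ with high probability. On this event $\phi(\zeta)=(\mathcal L-NF)(Z(z)+\zeta P)$ continues holomorphically to $|\zeta|\le r^2$, with $\phi'=O(N)$. By Proposition 4.1, $\phi(ijr)\prec1$. So Lemma 4.2 gives $\phi(0)=\phi(i)+O_\prec(1/r)$, and we apply (4.2) to $\phi(i)$. The claim about $\mathcal K$ is Lemma 4.3(a), used in each variable. ∎

### 4.3 Proof of Theorem 2.1

Parts (ii) and (iii) follow from part (i) and Lemmas A.3 and A.4. We prove (i).

Let $\eta=N^{-\gamma}$ and $f=f_N$. Since $\gamma<\gamma_*$, Proposition 4.4 applies for some $\tau>0$. Put $y=N^{-\delta}\eta$, with $0<\delta<\tau/20$ small enough for Lemma A.4. Let $\mathcal G(z)=-\partial_z(\mathcal L-NF)(z)$, which is the left side of (2.5), and set
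$$I(s)=\frac1\pi\int f(x)\operatorname{Im}\mathcal G(x+is)\,dx.$$
Then $I(0+)$ differs from $\operatorname{Tr}f(\mathcal H)$ by a deterministic number.

We use the Cauchy–Riemann equations, integration by parts and (2.5). For $N^{-C}\le s\le1$ they give
$$I'(s)\prec\frac{\|f'\|_1}s\lesssim\frac1s,\qquad I''(s)\prec\frac{\|f''\|_1}s\lesssim\frac1{\eta s}.$$
For smaller $s$ we use the trivial bound $|sI''(s)|\lesssim N/\eta$. Integrating $I''$ from $y$ to $\eta$ shows that $I'(y)\prec1/\eta$. Hence
$$I(0+)=I(y)-yI'(y)+\int_0^ysI''(s)\,ds=\frac1\pi\int f'(x)\operatorname{Im}(\mathcal L-NF)(x+iy)\,dx+O_\prec(N^{-\delta}).$$
By Proposition 4.4, for some $c>0$,
$$\operatorname{Tr}f(\mathcal H)-\mathbb E\operatorname{Tr}f(\mathcal H)=\sum_k\mathfrak d_k+O_\prec(N^{-c}),\qquad \mathfrak d_k=\frac1\pi\int f'(x)\operatorname{Im}\mathfrak m_k\big(Z(x+iy)+iP\big)\,dx.$$
The $\mathfrak d_k$ are martingale differences, and $\sum_k\mathbb E\,\mathfrak d_k^4\to0$ by (3.2). With $z=x+iy$ and $z'=x'+iy$, (4.3) and Proposition 4.4 give
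$$\sum_k\mathbb E_{k-1}\mathfrak d_k^2=\frac1{2\pi^2}\iint f'(x)f'(x')\operatorname{Re}\big(\mathcal K(z,\bar z')-\mathcal K(z,z')\big)\,dx\,dx'+O_\prec(N^{-c}).$$

Each trace over $\mathbb C^n$ in (4.1) is a bounded algebraic function of $z$ in each half-plane, by Lemma A.4. It therefore has a limit at $E_0$ from each half-plane. Since $\int f'=0$ and $\|f'\|_1=O(1)$, these terms contribute $o(1)$. The logarithmic term contributes
$$\frac1{\beta\pi^2}\iint f'(x)f'(x')\log\left|\frac{\mathcal D(z,z')}{\mathcal D(z,\bar z')}\right|dx\,dx', \tag{4.9}$$
which converges to $\sigma^2[g]$ by Lemma A.4. The martingale central limit theorem [12, Corollary 3.1] finishes the proof. ∎

## Appendix A. The free resolvent and the Dyson equation

**Lemma A.1.** *Equation (2.2) holds on $\mathbb D$. For $Z,Z'\in\mathbb D$,*
$$\mathsf E[\mathsf G(Z)R\,\mathsf G(Z')]=\sum_{j\ge0}\Phi_{Z,Z'}^j[MRM']. \tag{A.1}$$
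*If $K\ge2$ bounds the norms of $\mathsf W,Z,Z',\mathsf G(Z),\mathsf G(Z')$, then $\|\Phi_{Z,Z'}^j\|\lesssim K^C(1-K^{-C})^j$.*

*Proof.* Let $\mathcal P[R]$ be the left side of (A.1). For $Z,Z'\in\mathbb H$ and small $R$, consider (2.2) for $\mathsf W\oplus\mathsf W$ at $\left(\begin{smallmatrix}Z&R\\0&Z'\end{smallmatrix}\right)$. Its upper right block reads $\mathcal P[R]=MRM'+\Phi_{Z,Z'}[\mathcal P[R]]$. This identity and (2.2) extend to $\mathbb D$ by analytic continuation.

Take $Z'=Z^*$ and $R=I$. Then $K^{-C}\le MM^*\le\mathcal P[I]\le K^2$. Hence $\Phi_{Z,Z^*}[\mathcal P[I]]\le(1-K^{-C})\mathcal P[I]$, which proves the power bound for the positive map $\Phi_{Z,Z^*}$. The general case follows from the Cauchy–Schwarz inequality
$$\|\Phi_{Z,Z'}^j[R]\|\le\|\Phi_{Z,Z^*}^j[I]\|^{1/2}\,\|R\|\,\|\Phi_{Z'^*,Z'}^j[I]\|^{1/2}. \tag{A.2}$$
Iterating the identity for $\mathcal P$ gives (A.1). ∎

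**Lemma A.2.** *For bounded $z$ with $\eta=\operatorname{Im}z>0$, the operator $\mathsf G=\mathsf G(z)$ satisfies*
$$\|\mathsf G\|\lesssim\eta^{-1},\qquad \mathsf G\mathsf G^*\sim\mathsf G^*\mathsf G\sim1+\eta^{-1}\operatorname{Im}\mathsf G.$$
*In particular, at $z=E_0+i\eta$,*
$$\mathsf E\,\mathsf G\mathsf G^*\sim\mathsf E\,\mathsf G^*\mathsf G\sim\frac{\widehat V}\eta,\qquad \|\mathsf G\widehat V^{-1/2}\|^2+\|\widehat V^{-1/2}\mathsf G\|^2\lesssim\frac1{\eta\theta}.$$

*Proof.* We have $\operatorname{Im}\mathsf G=\eta\,\mathsf G^*J\mathsf G=\eta\,\mathsf GJ\mathsf G^*$, and $\mathsf G^{-1}$ is bounded. This gives the lower bounds and settles case (I). In case (II), the free version of (2.1) shows that $\|\mathsf G\|\lesssim1/\eta$. It also shows that $\mathsf G=\mathsf A+\mathsf UJ\mathsf G$ with bounded $\mathsf A,\mathsf U$ independent of $z$. Hence $\mathsf G^*\mathsf G\lesssim1+\mathsf G^*J\mathsf G$. The same argument at $\bar z$ bounds $\mathsf G\mathsf G^*$. ∎

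**Lemma A.3.** *For every $E_0$ and small $\eta$ we have $\theta(\eta)\gtrsim\eta^{3/2}$. If $E_0$ is regular, then $\theta(\eta)\gtrsim\eta|\log\eta|^{-C}$.*

*Proof.* Let $z=E_0+i\eta$. Realize $s_a=\mathsf c_a+\mathsf c_a^*$ by creation operators on the full Fock space, so that $\mathsf c_a^*\mathsf c_b=\delta_{ab}$. Put $\mathsf B=\sum_aB_a\otimes\mathsf c_a$. Then $\mathsf B^*R\mathsf B=\Gamma[R]$, and (2.2) gives
$$\mathsf W-Z(z)=(1-\mathsf b)M^{-1}(1-\mathsf a),\qquad \mathsf a=-M\mathsf B,\quad \mathsf b=-\mathsf B^*M.$$
Define
$$Q_j=\Phi_{z,\bar z}^j[MM^*]+\Phi_{\bar z,z}^j[M^*M],\qquad p_j=\operatorname{Tr}\widehat V^{-1}Q_j .$$
By Lemmas A.1 and A.2, $\sum_jQ_j\lesssim\widehat V/\eta$, so $\sum_jp_j\lesssim1/\eta$. Different words of length $j$ in the $\mathsf c_a$ are isometries with orthogonal ranges. Therefore
$$\|\widehat V^{-1/2}\mathsf a^jM\|^2+\|M\mathsf b^j\widehat V^{-1/2}\|^2\le p_j. \tag{A.3}$$
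The $p_j$ decay exponentially, so $1-\mathsf a$ and $1-\mathsf b$ are invertible. For $l\ge1$ the factorization gives
$$(1-\mathsf a^{l+1})\,\mathsf G\,(1-\mathsf b^{l+1})=\sum_{j,k=0}^l\mathsf a^jM\mathsf b^k .$$

Multiply this identity by $\widehat V^{-1/2}$ on both sides. By (A.3), a summand on the right has norm $O(\sqrt{p_jp_{k-1}})$ if $k\ge1$, and $O(\sqrt{p_j/\eta})$ if $k=0$. The whole sum is thus $O(l/\eta)$. On the left, $\widehat V^{-1/2}\mathsf a^{l+1}$ and $\mathsf b^{l+1}\widehat V^{-1/2}$ have norm $O(\sqrt{p_l})$. Lemma A.2 now gives
$$\frac1\theta\lesssim\frac l\eta+\sqrt{\frac{p_l}{\eta\theta}}+\frac{p_l}\eta,\qquad\text{and hence}\qquad \frac1\theta\lesssim\frac{l+p_l}\eta. \tag{A.4}$$
Some $1\le l\le\eta^{-1/2}$ has $p_l\lesssim\eta^{-1/2}$. This proves the first claim.

Now let $E_0$ be regular, so that $M(z)=M_0+O(\eta)$. Let $\Pi$ be the projection onto $\ker\operatorname{Im}M_0$. Then $\widehat V^{-1}\lesssim1+\Pi/\eta$ and $\operatorname{Tr}\Pi\widehat V\lesssim\eta$. Thus $\sum_j\operatorname{Tr}\Pi Q_j\lesssim1$ uniformly in $\eta$.

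By Fatou's lemma, the nonnegative sequence $\operatorname{Tr}\Pi Q_j$ is summable at $\eta=0$. It satisfies a linear recurrence with constant coefficients, so it decays exponentially.

At $\eta=0$ the two maps $\Phi$ have spectral radius at most one, so their powers grow at most polynomially. They change by $O(\eta)$ when $\eta>0$. For $l=\lceil C_1|\log\eta|\rceil$, Duhamel's formula gives $\|Q_l\|\lesssim l^C$ and $\|Q_l-Q_l|_{\eta=0}\|\lesssim\eta l^C$. If $C_1$ is large, it follows that $p_l\lesssim l^C$. Now use (A.4). ∎

**Lemma A.4.** *The entries of $M(z)$, $z\in\mathbb C_+$, are algebraic functions. The limits $\mathcal D_\pm$ exist and do not vanish. For $y=N^{-\delta}\eta$ with small $\delta>0$, the integral (4.9) converges to (2.3). The set $\mathcal E$ is finite, and $\sigma^2[g]=\kappa(E_0)\sigma_0^2[g]$ for $E_0\notin\mathcal E$.*

*Proof.* *Algebraicity.* The solution of (2.2) on $\mathbb H$ is characterized by polynomial equations and inequalities. Its limit $M(z)$ is therefore a semialgebraic function, by the Tarski–Seidenberg theorem [6]. Each entry thus satisfies a nontrivial polynomial equation on the line $\operatorname{Im}z=1$. By the identity theorem the equation holds on $\mathbb C_+$.

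Consequently only finitely many energies are not regular. Near any $E_0$, and in each half-plane, $M$ is a convergent Laurent series in $(z-E_0)^{1/\nu}$ with finite principal part, for some $\nu\in\mathbb N$.

*Convergence of the variance.* By Lemma A.1, $\mathcal D$ has no zeros. Put $s=\zeta^{1/\nu}$ and $s'=\zeta'^{1/\nu}$. Uniformly for bounded $\zeta\in\mathbb C_+$ and $\zeta'\in\mathbb C_\pm$,
$$\mathcal D(E_0+\eta\zeta,E_0+\eta\zeta')=\eta^{a_\pm}(ss')^{-p}\big(\mathcal Q_\pm(s,s')+O(\eta^{1/\nu})\big),$$
where $\mathcal Q_\pm$ is a nonzero homogeneous polynomial. By Hurwitz's theorem it has no zeros for these $\zeta,\zeta'$. The prefactors do not contribute to (4.9), because $\int g'=0$.

The polynomial $\mathcal Q_\pm$ is a constant times a product of factors $s'$ and $s-\omega s'$. In each of the latter, $\omega s'$ lies outside the open sector traced by $s$. For $|\operatorname{Im}\zeta|=|\operatorname{Im}\zeta'|=N^{-\delta}$ every factor therefore has modulus $\gtrsim N^{-\delta}$. So the error $O(\eta^{1/\nu})$ is negligible if $\delta$ is small.

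Moreover $|s-\omega s'|\gtrsim|\zeta-\omega^\nu\zeta'|$. The logarithms of the factors are thus bounded in $L^2_{\rm loc}$ as functions of $(\operatorname{Re}\zeta,\operatorname{Re}\zeta')$. They converge almost everywhere to their boundary values, and the convergence of (4.9) follows.

*Generic energies.* The nonzero algebraic function $\mathcal D(z,z)$ has finitely many boundary zeros. The function $\kappa$ is semialgebraic and integer valued, so it has finitely many discontinuities. Hence $\mathcal E$ is finite.

At a regular $E$, the map $T(\eta)=1-\Phi_{E+i\eta,E-i\eta}$ is analytic at $\eta=0$. By (A.1) and Lemma A.2, $\|T(\eta)^{-1}\|\lesssim1/\eta$. All exponents in its local Smith form are therefore $0$ or $1$. Thus $\det T$ vanishes at $0$ to order exactly $\kappa(E)$.

Let $E_0\notin\mathcal E$. The order just computed is the same for all real $E$ near $E_0$. Hence the continuation of $\mathcal D$ from $\mathbb C_+\times\mathbb C_-$ equals $(z-z')^{\kappa(E_0)}$ times a holomorphic function that is nonzero at $(E_0,E_0)$. So $\mathcal D_-$ is a multiple of $(\zeta-\zeta')^{\kappa(E_0)}$, while $\mathcal D_+$ is constant. Plancherel's theorem gives
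$$-\iint g'(x)g'(y)\log|x-y|\,dx\,dy=\frac12\iint\frac{(g(x)-g(y))^2}{(x-y)^2}\,dx\,dy,$$
which turns (2.3) into $\kappa(E_0)\sigma_0^2[g]$. ∎
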